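# From Few Scales to Exact Fisher Market Equilibria in Subcubic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a truly subcubic algorithm for computing an exact equilibrium of a linear Fisher market. For a market with $n$ buyers and goods, and integer budgets and utilities of size at most $U$, the algorithm is deterministic and uses $n^{5/2+o(1)}\log^{O(1)}(2U)$ bit operations. For polynomially bounded data, this improves on the $O(n^4\log n)$ arithmetic operations of Orlin's algorithm (STOC 2010).

The result rests on a structural theorem. The payments and slacks of an equilibrium can be exponentially small, but they occupy only $O(\sqrt n)$ orders of magnitude. We follow the central path to exponential accuracy, and pass each buyer–good pair to a flow solver only $O(\sqrt n)$ times, always with numbers of polylogarithmic length.

## 1 Introduction

A *linear Fisher market* consists of a set $B$ of buyers and a set $J$ of divisible goods, each in unit supply. Buyer $i$ has a budget $b_i\in\{1,\dots,U\}$ and derives utility $u_{ij}\in\{0,\dots,U\}$ per unit of good $j$. An *equilibrium* consists of prices and payments such that all budgets are spent, all goods are sold, and each buyer pays only for goods that maximize her utility per unit of money. We let $n=|B|+|J|$, and let $m\le n^2$ be the number of positive utilities.

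Equilibria are the optimal solutions of convex programs due to Eisenberg and Gale [EG59] and to Shmyrev [Shm09]. The equilibrium prices are unique and rational, so it makes sense to ask for them exactly. Devanur, Papadimitriou, Saberi and Vazirani [DPSV08] gave the first combinatorial polynomial algorithm, and Ye [Ye08] gave an interior point method. Orlin [Orl10] obtained a strongly polynomial algorithm with $O(n^4\log n)$ arithmetic operations, and Végh [Veg16] extended strong polynomiality to a class of convex flow problems. Exact recovery from price adjustment processes is studied in [CJS25].

*Approximate* equilibria can be found much faster. Shmyrev's program is a convex-cost flow problem, so the almost-linear time flow algorithms [CKL+22, BCK+23] solve it to inverse polynomial accuracy in $m^{1+o(1)}$ time when $U=n^{O(1)}$. See also [TS26] for an approach through concave generalized flows.

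**The cubic barrier.** These results do not give fast exact algorithms. Equilibrium prices involve products of up to $n$ utilities, and the standard rounding arguments require about $n\log(nU)$ bits of accuracy. Even a method that gains one bit in linear time therefore needs time of order $mn$, which is cubic for dense markets. To our knowledge, it has been open whether an exact equilibrium can be computed in $O(n^{3-\varepsilon})$ time. This is so even for polynomially bounded data, and even if arithmetic on long numbers has unit cost.

### 1.1 Our results

We answer this question affirmatively. Running times count bit operations on a random access machine, and $\tilde O(\cdot)$ hides factors polynomial in $\log(nU)$.

**Theorem 1.1 (Subcubic exact equilibrium).** *There is a deterministic algorithm that computes the prices and payments of an equilibrium of a linear Fisher market, as explicit fractions, in $n^{5/2+o(1)}\log^{O(1)}(2U)$ time. With randomization, the expected running time is $\tilde O(n^{5/2})$.*

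For dense markets with polynomially bounded data, this is the input length to the power $5/4+o(1)$. The algorithm is not strongly polynomial, and we do not know whether the exponent $5/2$ can be lowered to $2$.

The exponent comes from the following theorem. The *slack* of a buyer–good pair is the logarithm of the factor by which the good falls short of the buyer's best utility per unit of money. For a base $\Gamma=(nU)^{\Theta(\log n)}$, a number $z>0$ has *scale* $k$ if $\Gamma^{-k-1}<z\le\Gamma^{-k}$.

**Theorem 1.2 (Few scales).** *In an equilibrium whose payments are supported on a forest, the positive payments and the positive slacks have $O(\sqrt n)$ distinct scales.*

### 1.2 Overview of the algorithm

We view each pair with positive utility as an arc $e$, with payment $x_e$ and slack $s_e$. In round $t$ we approximate the point of the central path with $x_es_e=\Gamma^{-2t}$. After $O(n)$ rounds, this point can be rounded to an exact equilibrium. Each arc has an integer *label* $\ell_e$ with
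$$x_e\approx\Gamma^{-(t-\ell_e)},\qquad s_e\approx\Gamma^{-(t+\ell_e)}.$$
We can afford only about $n^{3/2}$ time per round, so a typical round must leave most arcs unread.

**Windows.** To update the arcs with label $h$, we contract the arcs with much larger labels and delete those with much smaller labels. What remains is a convex flow instance with short numbers. It has arc costs at scale $t+h$ and node demands at scale $t-h$. A comparison lemma shows that its solution predicts the next payments on the arcs with label $h$.

**Skipping windows.** If the costs of this instance are negligible, the payments stay constant. If its demands are negligible, the slacks stay constant. In either case we update all arcs with label $h$ by changing one counter. Both conditions can be tested in $\tilde O(n)$ time.

We call the solver only if both tests fail. Then $t-h$ and $t+h$ are both close to scales of the equilibrium. For a fixed arc, $t-\ell_e$ and $t+\ell_e$ are essentially nondecreasing in $t$. By Theorem 1.2, each arc therefore reaches the solver only $O(\sqrt n)$ times.

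**Comparison to earlier work.** Grouping the variables of the central path into layers by magnitude is due to Vavasis and Ye [VY96]. The nearly straight parts of the path are studied further in [ADL+22]. Restricting a weakly polynomial solver to the arcs near the current scale, and bounding how often an arc is used, appears in the maximum flow algorithms of Orlin [Orl13] and of Dadush, Orlin, Sidford and Végh [DOSV25].

Karczmarz, Nadara and Sokołowski [KNS24] raised the general question of the bit complexity of exact graph problems in which long rationals arise. Their $\tilde O(n^{2.5})$ algorithm for shortest paths with negative rational weights also uses a threshold of about $\sqrt n$ digits, together with the fact that short paths have short descriptions. Lemma 3.1 is a multiplicative form of this fact. The new ingredients here are Theorem 1.2 and the tests that let the algorithm exploit it without knowing the scales.

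### 1.3 Overview of the paper

Section 2 contains preliminaries, and Section 3 proves Theorem 1.2. Section 4 introduces windows. Section 5 presents the algorithm, and Section 6 analyzes it. Section 7 supplies the data structures. Appendix A reduces the convex flow problems to linear ones.

## 2 Preliminaries

Let $K=nU$ and $\lambda=\lceil\log_2n\rceil+1$. Let $\Gamma$ be the least power of two with $\Gamma\ge K^{100\lambda}$. A *digit* is a digit in base $\Gamma$, and has $\tilde O(1)$ bits. We use without comment that $\Gamma$ exceeds the small polynomials in $n$, $m$ and $K$ that occur below.

**Graphs.** Let $V=B\cup J$. Let $E$ contain an arc $e=(i,j)$ of cost $c_e=\ln u_{ij}$ whenever $u_{ij}>0$. As usual, we assume that no node is isolated. Walks, cycles and forests refer to the underlying undirected graph.

For a walk $P$ and $z\in\mathbb R^E$, let $z(P)$ be the sum of $z$ along $P$, where arcs traversed backwards count negatively. For a flow $x$, let $\operatorname{ex}_x(S)$ be the inflow minus the outflow of the node set $S$.

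**Equilibria.** A potential $y\in\mathbb R^V$ defines prices $p_j=e^{y_j}$ for $j\in J$, and slacks $s_e=y_j-y_i-c_e$ for $e=(i,j)$. We write $b(S)$ for the total budget of the buyers in $S$, and $p(S)$ for the total price of the goods in $S$. A pair $(x,y)$ is *feasible* if $x\ge0$, $s\ge0$, and
$$\operatorname{ex}_x(S)=p(S)-b(S)\qquad\text{for all }S\subseteq V.$$
It is an *equilibrium* if also $x_es_e=0$ for all $e$. In this case $e^{y_i}$ is the price that buyer $i$ pays per unit of utility.

An equilibrium exists, and its potential $y^*$ is unique [EG59]. We denote its prices and slacks by $p^*$ and $s^*$. The equilibrium payments form a transportation polytope $\mathcal X^*$, whose vertices are supported on forests. We fix a vertex $x^*$, with support $F^*$.

Every buyer pays at least $1/n$ for some good. Hence $e^{y^*_i}\ge1/K$, and consequently $1/K\le p^*_j\le K$ and $s^*_e\le2\ln K$.

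**Balanced potentials.** Let $S$ be a tree whose arcs have zero slack under $y$, and let $v\in S$. Let $D$ be the product of the utilities on the arcs of $S$. Then
$$w_{v'}:=D\,e^{y_{v'}-y_v}\ \text{ is a positive integer of size at most }U^{2|S|-2}\quad\text{for all }v'\in S. \tag{1}$$

**Lemma 2.1.** *Let $F$ be a forest on $V$ with $p^*(S)=b(S)$ for each of its trees $S$. There is a unique potential $y^F$, with prices $p^F$, that has zero slack on $F$ and satisfies $p^F(S)=b(S)$ for each tree. Moreover,
$$\|y^F-y^*\|_\infty\le n\max_{e\in F}s^*_e.$$
In $\tilde O(n^2)$ time we can compute $p^F$ exactly, and $p^F$ and $y^F$ to $O(n)$ digits.*

*Proof.* On a tree $S$, the only solution is $e^{y^F_{v'}}=b(S)\,w_{v'}/\sum_{j\in S\cap J}w_j$. These are $n$ fractions of $\tilde O(n)$ bits. Each of them, and its logarithm, can be computed in $\tilde O(n)$ time [Bre76].

The difference $y^F-y^*$ varies by at most $n\max_{e\in F}s^*_e$ on $S$. Since $p^F(S)=p^*(S)$, it is nonnegative at some good of $S$ and nonpositive at some good of $S$. ∎

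### 2.1 The central path

For an integer $t\ge100$, let $x(t)$ minimize
$$\sum_{j\in J}(p_j\ln p_j-p_j)-\sum_{e\in E}c_ex_e-\Gamma^{-2t}\sum_{e\in E}\ln x_e \tag{2}$$
over the positive payments that exhaust all budgets, where $p_j=\sum_ix_{ij}$. This is Shmyrev's program with a logarithmic barrier, and it has a unique minimizer. The optimality conditions give a potential $y(t)$ such that $(x(t),y(t))$ is feasible and $x_e(t)s_e(t)=\Gamma^{-2t}$ for all $e$. The index $t=\infty$ refers to an arbitrary equilibrium.

**Lemma 2.2.** *For $100\le t\le t'\le\infty$ with $t$ finite:*

1. *$x(t')\le2m\,x(t)$ and $s(t')\le2m\,s(t)$.*
2. *$\|y(t)-y^*\|_\infty\le\Gamma^{-t+1}$ and $\|p(t)-p^*\|_1\le\Gamma^{-t+1}$.*

*Proof.* Let $\mu=\Gamma^{-2t}$, and mark the quantities for $t'$ by primes. Feasibility gives
$$0\le\sum_{j\in J}(p_j-p'_j)(y_j-y'_j)=\sum_e(x_e-x'_e)(s_e-s'_e)=m\mu+m\mu'-\mu\sum_e\Big(\frac{x'_e}{x_e}+\frac{s'_e}{s_e}\Big).$$
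This proves the first part.

Now take $t'=\infty$ and let $z=y_j-y^*_j$ for a good $j$. The identity gives $z(e^z-1)\le Km\mu$, so $|z|\le\sqrt{2Km\mu}$. Each buyer $i$ has an arc $e=(i,j)$ with $x^*_e\ge1/n$. On this arc $s^*_e=0$, and $s_e\le2mn\mu$ by the first part. Since $y_i-y^*_i=y_j-y^*_j-s_e$, the second part follows. ∎

### 2.2 Convex flow solver

**Theorem 2.3 ([BCK+23], [Wic26]).** *A minimum-cost flow instance with $M$ arcs and integer data of absolute value at most $W\ge2$ can be solved exactly in deterministic $M^{1+o(1)}\log^{O(1)}W$ time, and in expected $M\log^{O(1)}(MW)$ time.*

We use this theorem only through the following lemma, which is proved in Appendix A.

**Lemma 2.4.** *Fix a constant integer $k\ge1$. Consider a digraph with $M=O(n^2)$ arcs, in which each arc $a$ has an interval $I_a$ and a cost function $f_a$ on $I_a$. Assume that:*

- *the endpoints of $I_a$ are multiples of $\Gamma^{-k}$ of absolute value at most $\Gamma^k$, and some circulation lies in these intervals;*
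- *$f_a$ is $\Gamma^k$-Lipschitz and $\Gamma^{-k}$-strongly convex, and can be evaluated to any constant number of digits in $\tilde O(1)$ time.*

*Then the cheapest circulation can be found to within $\Gamma^{-k}$ in every coordinate. This takes $\tilde O(M)$ time and $\tilde O(1)$ minimum-cost flow computations, each with $\tilde O(M)$ arcs and integer data of size $\Gamma^{O(1)}$.*

## 3 The Scales of an Equilibrium

Let $\Sigma$ be the set of scales of the positive entries of $x^*$ and $s^*$. All of them are at least $-1$. For a subtree $S$ of $F^*$ with at least one arc, let
$$\epsilon(S)=\ln\frac{b(S)}{p^*(S)}.$$
If $S$ is a whole tree of $F^*$, then $\epsilon(S)=0$. The next lemma shows that a tiny nonzero quantity must involve many nodes.

**Lemma 3.1 (Separation).** *Let $P$ be a walk with $r$ arcs.*

1. *If $P$ is closed, then $s^*(P)=-c(P)$ is zero or has absolute value at least $K^{-r}$.*
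2. *If $P$ leads from a subtree $S$ of $F^*$ to a subtree $S'$, then $\epsilon(S')-\epsilon(S)+s^*(P)$ is zero or has absolute value at least $K^{-2|S|-2|S'|-r}$.*

*Proof.* Say that a fraction has height $H$ if its numerator and denominator are positive integers at most $H$. Its logarithm is then zero or has absolute value at least $1/H$. The number $e^{c(P)}$ has height $K^r$, which proves the first part.

Let $P$ lead from $v\in S$ to $v'\in S'$. By (1), the number $\rho=e^{\epsilon(S)+y^*_v}$ equals $b(S)D/\sum_{j\in S\cap J}w_j$, and so has height $K^{2|S|}$. Define $\rho'$ in the same way for $S'$ and $v'$. Since $s^*(P)=y^*_{v'}-y^*_v-c(P)$, the quantity in the second part is $\ln(\rho'/\rho)-c(P)$. ∎

**Corollary 3.2.** *Every positive entry of $s^*$, and of any vertex of $\mathcal X^*$, is at least $\Gamma^{-n}$.*

*Proof.* For a slack, apply Lemma 3.1(2) to the arc and the trees containing its ends. A payment on a tree arc equals $|b(S)-p^*(S)|$ for one side $S$ of the arc. By (1), the prices in that tree have a common denominator at most $K^{2n}$. ∎

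*Proof of Theorem 1.2.* Let $R=\lceil\sqrt n\rceil$. It suffices to count the scales $k\ge R+2$. Call a node set *small* if it has at most $R$ nodes, and *large* otherwise. We use the following packing bound twice.

> A set of nodes that lie in large trees of $F^*$, at pairwise distance more than $R$ in $F^*$, has at most $2n/R$ elements.

Indeed, the balls of radius $\lfloor R/2\rfloor$ around these nodes are disjoint, and each has at least $R/2$ nodes.

**Payments.** Let $F_k=\{e:x^*_e>\Gamma^{-k}\}$. Every component $C$ of $(V,F_k)$ satisfies $|b(C)-p^*(C)|\le n\Gamma^{-k}$. In particular, $C$ is not a single node.

Suppose that $x^*_e$ has scale $k$. Contract the components of $F_k$ in $F^*$, and decompose the remaining flow into at most $n$ paths from sources to sinks. Some path through $e$ carries more than $\Gamma^{-k-1}/n$. Its ends are two distinct components of $F_k$ that lie in one component of $F_{k+2}$. Each end $C$ satisfies
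$$\Gamma^{-k-2}\le|\epsilon(C)|\le\Gamma^{-k+1}. \tag{3}$$

First consider the scales $k$ for which both ends are large. The large components of the forests $F_k$, for $k$ of a fixed parity, form a laminar family with at most $n/R$ minimal members. Two of its members can therefore merge fewer than $n/R$ times. So there are at most $2n/R$ such scales.

For every other scale $k$, pick a small end $C_k$ and a node $v_k\in C_k$. The tree of $F^*$ containing $v_k$ is large. Otherwise, Lemma 3.1(2) for $C_k$, that tree and the empty walk would contradict (3).

If $k'\ge k+4$ is another such scale, then (3) gives
$$0<|\epsilon(C_k)-\epsilon(C_{k'})|\le2\Gamma^{-R-1}<K^{-5R}.$$
Paths in $F^*$ have zero slack, so Lemma 3.1(2) shows that $v_k$ and $v_{k'}$ are at distance more than $R$. By the packing bound, each residue class modulo $4$ contains at most $2n/R$ such scales.

**Slacks.** In the large trees of $F^*$, choose a maximal set of centers at pairwise distance more than $R$. Assign each node of a large tree to a center within distance $R$. The nodes assigned to one center form a *group*. All nodes of small trees together form one further group. There are $N\le2n/R+1$ nonempty groups.

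Fix a parity. For each scale $k\ge R+2$ of this parity that occurs in $s^*$, select one arc whose slack has scale $k$. View the selected arcs as a multigraph on the groups, with loops allowed, and suppose that there are more than $2N$ of them. Then some subgraph has minimum degree at least three, and so there is a cycle of length at most $2\lambda$.

Join consecutive arcs of this cycle by paths of $F^*$ through the centers. If the cycle visits the group of small trees, leave it open there. We obtain a walk $P$ with at most $6\lambda R$ arcs that is closed or has both ends in small trees. By Lemma 3.1, $s^*(P)$ is zero or has absolute value at least $K^{-10\lambda R}\ge\Gamma^{-R}$.

On the other hand, $s^*(P)$ is a signed sum of slacks whose scales are at least $R+2$ and differ pairwise by at least two. The largest term dominates the sum, so $0<|s^*(P)|\le2\Gamma^{-R-2}$. This is a contradiction. Hence the slacks have at most $4N$ scales $k\ge R+2$. ∎

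## 4 Valid States and Windows

Let $T=n+200$. The algorithm maintains the following information for $t=100,\dots,T$.

**Definition 4.1 (Valid state).** A *state* at time $t$ consists of a set $L\subseteq E$ of *live* arcs and an estimate $\tilde x_e=\kappa_e\Gamma^{\ell_e-t}$ for each $e\in L$. The *label* $\ell_e$ is an integer, and $\kappa_e\in[1,\Gamma)$ has a constant number of digits. The state is *valid* if:

- (A) every live arc has $\ell_e\ge-29$ and $|\ln(\tilde x_e/x_e(t))|\le t/\Gamma$;
- (B) every other arc has $s^*_e>0$, and $x_e(t')\le\Gamma^{-t'-25}$ for all finite $t'\ge t$.

The live arcs with a common label form a *class*.

Fix a valid state at time $t$. By (A) and Lemma 2.2(1), every live arc satisfies, for $t'\in\{t,t+1\}$,
$$\Gamma^{\ell_e-t-4}\le x_e(t')\le\Gamma^{\ell_e-t+4},\qquad\Gamma^{-\ell_e-t-4}\le s_e(t')\le\Gamma^{-\ell_e-t+4}. \tag{4}$$
The two upper bounds also hold for $x^*_e$ and $s^*_e$. In particular, $s^*_e\le\Gamma^{-t+33}$ on $L$.

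**Expiring arcs.** An arc with $\ell_e\le-10$ is *expiring*. It has $s_e(t)\ge\Gamma^{-t+6}$, so Lemma 2.2(2) gives
$$s_e(t')=(1\pm\Gamma^{-4})\,s_e(t)\qquad\text{for }t\le t'\le\infty. \tag{5}$$

**Skeletons.** A *skeleton* of an arc set $A$ is a subset of at most $2n$ arcs that contains, for each $e=(i,j)\in A$, a path $P_e$ from $i$ to $j$ with at most $2\lambda$ arcs. It can be found in $\tilde O(n+|A|)$ time (Lemma 7.1). We keep a skeleton of each class.

If $A\subseteq L$, the closed walk formed by $e$ and $P_e$ has slack at most $(2\lambda+1)\Gamma^{-67}$ in absolute value. Lemma 3.1(1) then gives the exact identity
$$c_e=c(P_e). \tag{6}$$

**Forests.** Let $F$ be a spanning forest of $(V,L)$ of maximum total label. For every threshold, the arcs of $F$ above the threshold have the same components as the live arcs above the threshold.

We also keep a *reference forest* $\hat F$, which may be any spanning forest of $(V,L)$. By (B), Lemma 2.1 applies to it. Write $\hat y$ and $\hat p$ for its potential and prices. Lemmas 2.1 and 2.2 give
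$$\|\hat y-y(t')\|_\infty\le\Gamma^{-t+34},\qquad\|\hat p-p(t')\|_1\le\Gamma^{-t+34}\qquad\text{for }t\le t'\le\infty. \tag{7}$$

### 4.1 Window instances

**Definition 4.2 (Window).** A *window* $[h_1,h_2]$ is either the *base window* $[-9,50]$, or an *upper window* $[h,h]$, where $h\ge51$ is the label of a class. A live arc is

- a *target* if $h_1\le\ell_e\le h_2$;
- *middle* if $h_1-20\le\ell_e\le h_2+20$;
- *high* if $\ell_e>h_2+20$.

The arcs of $E$ that are neither middle nor high are *low*. The *units* of the window are
$$\alpha=\Gamma^{h_1-t-14}\ \text{ for payments},\qquad\beta=\Gamma^{-h_2-t-14}\ \text{ for slacks}.$$

Every live arc is either expiring or a target of exactly one window. By (4) and (B), for $t'\in\{t,t+1\}$,
$$\begin{aligned}
&x_e(t')\le\Gamma^{-2}\alpha&&\text{on low arcs},\\
&s_e(t')\le\Gamma^{-2}\beta&&\text{on high arcs},\\
&x_e(t')\ge\Gamma^{10}\alpha\ \text{ and }\ s_e(t')\ge\Gamma^{10}\beta&&\text{on targets}.
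\end{aligned} \tag{8}$$

The *window instance* has one node for each component $C$ of the graph of high arcs on $V$. Its arcs are the middle arcs, some of which may be loops. To define its data, we choose a potential $\pi$ and numbers $q_C$.

- In the base window, $\pi=\hat y$ and $q_C=\hat p(C)$.
- In an upper window, $\pi$ is any potential with zero slack on the high and middle arcs of $F$, and $q_C=0$.

The *costs* and *demands* are
$$\gamma_e=\pi_j-\pi_i-c_e\quad\text{for }e=(i,j),\qquad d_C=\hat p(C)-b(C).$$
The number $q_C$ describes how the prices in $C$ respond to a change of potential. This response is negligible in upper windows.

In an upper window, the cost $\gamma_e$ of a middle or high arc equals $s^*(Q)$, where $Q$ is the closed walk formed by $e$ and its path in $F$. So it does not depend on the choice of $\pi$. In all windows, (4) and (7) give
$$|\gamma_e|\le\Gamma^{100}\beta\ \text{ on middle and high arcs},\qquad|d_C|\le\Gamma^{100}\alpha. \tag{9}$$

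**Definition 4.3.** A triple $(X,S,Z)$ of two arc vectors and a node vector is a *$\theta$-solution* of the window instance if
$$|S_e-\gamma_e-Z_{C'}+Z_C|\le\theta\beta\quad\text{for each arc $e$ from $C$ to $C'$},$$
$$|\operatorname{ex}_X(C)-d_C-q_CZ_C|\le\theta\alpha\quad\text{for each node }C.$$

The next lemma holds for any nonnegative numbers $q_C$.

**Lemma 4.4 (Comparison).** *Let $(\Delta X,\Delta S,\Delta Z)$ be the difference of two $\theta$-solutions, and suppose that $\Delta X_e\,\Delta S_e\le0$ for all arcs. Then every arc has $|\Delta X_e|\le2n\theta\alpha$ or $|\Delta S_e|\le2n\theta\beta$.*

*Proof.* Let $e$ have $|\Delta S_e|>2n\theta\beta$. By symmetry, assume that $\Delta S_e<0$, and so $\Delta X_e\ge0$. The value of $\Delta Z$ at the tail of $e$ exceeds its value at the head by more than $2(n-1)\theta\beta$. Between these two values, the sorted list of values of $\Delta Z$ has a gap of more than $2\theta\beta$.

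Let $A$ be the set of nodes above the gap. Every arc leaving $A$ has $\Delta S<0$, and hence $\Delta X\ge0$. Similarly, every arc entering $A$ has $\Delta X\le0$. Thus $\operatorname{ex}_{\Delta X}(A)\le-\Delta X_e$.

If $\Delta Z\ge0$ on $A$, the node conditions give $\operatorname{ex}_{\Delta X}(A)\ge-2n\theta\alpha$. Otherwise $\Delta Z<0$ outside $A$, and the node conditions for the complement give the same bound. Hence $\Delta X_e\le2n\theta\alpha$. ∎

**Lemma 4.5 (Restriction).** *Suppose that $|\gamma_e|\le\beta/\Gamma$ on the high arcs of $F$, and let $t'\in\{t,t+1\}$. Pick a node $v_C$ in each component, and set $Z_C(t')=y_{v_C}(t')-\pi_{v_C}$. Then $(x(t'),s(t'),Z(t'))$, restricted to the middle arcs, is a $1$-solution.*

*Proof.* Let $z=y(t')-\pi$, so that $s_e(t')=\gamma_e+z_j-z_i$ for every arc $e=(i,j)$. The high arcs of $F$ span each component $C$. By (8) and the assumption, $|z_v-Z_C(t')|\le\beta/2$ for all $v\in C$. This gives the arc conditions.

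The low arcs carry at most $\alpha/2$ in total. So it remains to show that the total price of $C$ at time $t'$ is within $\alpha/2$ of $\hat p(C)+q_CZ_C(t')$. In an upper window, this follows from (7) and $\alpha\ge\Gamma^{-t+37}$. In the base window, $p_j(t')=\hat p_je^{z_j}$. By (7), the error is at most $K(\beta+\Gamma^{-2t+68})$, which is at most $\alpha/2$ because $t\ge100$. ∎

### 4.2 Skipping a window

We apply two tests to a window.

- The *cost test* examines the high arcs of $F$ and the skeleton arcs of the middle classes. It computes their costs $\gamma_e$ to within $\Gamma^{-3}\beta$, and passes if all results are at most $\Gamma^{-2}\beta$ in absolute value.
- The *demand test* computes all $d_C$ to within $\Gamma^{-3}\alpha$, and passes if all results are at most $\Gamma^{-2}\alpha$ in absolute value.

By (6), $\gamma_e=\gamma(P_e)$. So if the cost test passes, then $|\gamma_e|\le\beta/\Gamma$ on *all* middle arcs.

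**Lemma 4.6 (Shifts).** *Suppose that one of the following cases holds, and define $\sigma$ accordingly.*

- *An upper window passes the cost test, and $\sigma=1$.*
- *An upper window passes the demand test, and $\sigma=-1$.*
- *The base window passes both tests, and $\sigma=0$.*

*Then $x_e(t+1)=(1\pm\Gamma^{-7})\,\Gamma^{\sigma-1}x_e(t)$ for every target $e$. In particular, no upper window passes both tests.*

*Proof.* Lemma 4.5 applies in all three cases. Consider the scaled triple
$$\big(\Gamma^{1-\sigma}x(t+1),\ \Gamma^{1+\sigma}s(t+1),\ \Gamma^{1+\sigma}Z(t+1)\big).$$
The slacks are scaled only when $|\gamma_e|\le\beta$ on all middle arcs. The payments are scaled only when $|d_C|\le\alpha$ for all $C$. If $q\ne0$, the two scaling factors agree. Hence the triple is a $2\Gamma^2$-solution.

On every arc, its payment and slack have product $\Gamma^{-2t}$, just as at time $t$. So Lemma 4.4 applies to this triple and $(x(t),s(t),Z(t))$. By (8), on each target the payments or the slacks agree up to relative error $4n\Gamma^{-8}$. Since the products are equal, the claim follows. ∎

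### 4.3 Solving a window

Let $q'_C=q_C+\Gamma^{-100}\alpha/\beta$ and $I_e=[\Gamma^{\ell_e-t-5},\Gamma^{\ell_e-t+5}]$. The *window program* is
$$\min_{X_e\in I_e}\ \ \sum_{e\text{ middle}}\big(\gamma_eX_e-\Gamma^{-2t-2}\ln X_e\big)+\sum_C\frac{(\operatorname{ex}_X(C)-d_C)^2}{2q'_C}. \tag{10}$$

**Lemma 4.7.** *Suppose that the window is an upper window, or that $\hat F=F$. Then the minimizer $X$ of (10) satisfies $X_e=(1\pm\Gamma^{-7})\,x_e(t+1)$ for every target $e$.*

*Proof.* The high arcs of $F$ have $\gamma_e=0$, so Lemma 4.5 applies. In an upper window, choose $\pi$ to agree with $y(t+1)$ at one node of each component of the high and middle arcs. Then $|Z_C(t+1)|\le\Gamma^{100}\beta$ by (4). In the base window, the same bound follows from (7). Therefore $(x(t+1),s(t+1),Z(t+1))$ is a $2$-solution of the instance with $q'$ in place of $q$.

Set $Z_C=(\operatorname{ex}_X(C)-d_C)/q'_C$, and $S_e=\gamma_e+Z_{C'}-Z_C$ for an arc from $C$ to $C'$. Then $(X,S,Z)$ is a $0$-solution of the same instance. The optimality conditions of (10) say that $X_e=\varphi_e(S_e)$, where
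$$\varphi_e(S)=\arg\min_{\xi\in I_e}\big(S\xi-\Gamma^{-2t-2}\ln\xi\big).$$
By (4), we also have $x_e(t+1)=\varphi_e(s_e(t+1))$. Each $\varphi_e$ is nonincreasing, so Lemma 4.4 applies.

By (8), on a target either $X_e$ is within relative error $4n\Gamma^{-10}$ of $x_e(t+1)$, or $S_e$ is within this error of $s_e(t+1)$. In the second case $\Gamma^{-2t-2}/S_e$ lies in $I_e$, and so it equals $X_e$. The claim follows in both cases. ∎

## 5 The Algorithm

**Algorithm 1: Exact-Equilibrium**

1. Call $\mathsf{Initialize}$ to obtain a valid state at time $100$.
2. For $t=100,\dots,T-1$:
   - (a) Compute $F$ from the skeletons of the classes. If $t=100$, or if arcs were discarded in the previous round, set $\hat F\leftarrow F$.
   - (b) Test the base window. If both tests pass, shift its target classes by $0$. Otherwise, set $\hat F\leftarrow F$ and call $\mathsf{Solve}$ on the base window.
   - (c) Test each upper window. If the cost test passes, shift its target class by $1$. If the demand test passes, shift it by $-1$. If both fail, call $\mathsf{Solve}$ on the window.
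   - (d) Shift the expiring classes by $-1$.
   - (e) Apply all changes. Discard the arcs with label at most $-30$, and update the classes and their skeletons.
3. Call $\mathsf{Round}$ and return its output.

Steps (b)–(d) all use the labels from the beginning of the round. Whenever $\hat F$ is set, we recompute $\hat y$ and $\hat p$ to $2T+O(1)$ digits.

### 5.1 Main subroutines

**Initialization.** Program (2) becomes a circulation problem when we add one node that supplies the budgets and collects the prices. For $t=100$, Lemma 2.2 shows that its minimizer has payments in $[\Gamma^{-201},\Gamma]$ and prices in $[\Gamma^{-1},\Gamma]$. We impose these bounds and apply Lemma 2.4. This gives estimates with relative error at most $\Gamma^{-2}$. We discard the arcs with label at most $-30$, and form the classes and their skeletons.

**Shifting and regrouping.** A class stores its label once, together with a list of its arcs and their values $\kappa_e$. To *shift* the class by $\sigma$, we add $\sigma$ to the label. Since $t$ also increases by one, this multiplies its estimates by $\Gamma^{\sigma-1}$.

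In step (e), a new class that consists of exactly one shifted class keeps its list and skeleton. Every other class is *rebuilt* from its arcs.

**The $\mathsf{Solve}$ subroutine.** Program (10) becomes a circulation problem when we add a node that collects $\operatorname{ex}_X(C)$ from each $C$. The new arcs get intervals containing all values allowed by the intervals $I_e$. We measure flow in units of $\alpha$ and the objective in units of $\alpha\beta$. By (9), the size conditions of Lemma 2.4 then hold for an absolute constant $k$. We compute the minimizer to relative error $\Gamma^{-7}$, and take its values on the targets as their new estimates.

**Rounding.** At time $T$, we output the prices $p^F$ of a spanning forest $F$ of the live arcs.

Let $E^+=\{e\in L:\tilde x_e\ge\Gamma^{-n-1}\}$, and let $F^+$ be a spanning forest of $E^+$ that maximizes the total estimate. Set $\bar x_e=\tilde x_e$ on $E^+\setminus F^+$, and $\bar x_e=0$ outside $E^+$. Determine $\bar x$ on $F^+$ from flow conservation.

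To keep the output short, we make one modification before the last step. In each class, we replace the payments on $E^+\setminus F^+$ by nonnegative payments on a subforest of those arcs, with the same sums at all nodes. This is done by cancelling cycles with dynamic trees [ST83], and it does not affect the values on $F^+$.

## 6 Analyzing the Algorithm

**Theorem 6.1.** *Algorithm 1 has the following properties.*

1. *The state is valid at all times $t=100,\dots,T$.*
2. *The output is an exact equilibrium.*
3. *There are $O(\sqrt n)$ classes at any time, and the reference forest is set $O(\sqrt n)$ times.*
4. *Each arc belongs to a solved window instance or to a rebuilt class in $O(\sqrt n)$ rounds.*
5. *The algorithm uses $\tilde O(n^{5/2})$ time, plus minimum-cost flow computations with integer data of size $\Gamma^{O(1)}$ and $\tilde O(n^{5/2})$ arcs in total.*

Theorem 1.1 follows from parts 2 and 5 together with Theorem 2.3.

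### 6.1 Maintaining valid states

The initial estimates satisfy the bound in (A). A shift increases the logarithmic error by less than $1/\Gamma$. This follows from Lemma 4.6, or from (5) for expiring arcs. After $\mathsf{Solve}$, the error on the targets is less than $1/\Gamma$ by Lemma 4.7. So (A) is maintained.

Suppose that $e$ is discarded because its label at time $t$ is at most $-30$. Its estimate is still accurate, so (4) and (5) hold for it. They give $s^*_e>0$ and
$$x_e(t')\le2\Gamma^{-2(t'-t)}x_e(t)\le\Gamma^{-t'-25}\qquad\text{for }t'\ge t.$$
This is (B), which proves part 1.

### 6.2 Correctness

At time $T$, every live arc has $s^*_e\le\Gamma^{-T+33}<\Gamma^{-n}$. By Corollary 3.2, these slacks are zero. Lemma 2.1 then shows that the output prices are $p^*$.

We claim that $E^+$ is exactly the set of arcs that carry money in some equilibrium. Such an arc is live by (B), and it is positive at some vertex of $\mathcal X^*$. Corollary 3.2 and Lemma 2.2(1) give $x_e(T)\ge\Gamma^{-n}/(2m)$, so $e\in E^+$.

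Now let $e$ be zero in every equilibrium. Decompose $x(T)-x^*$ into paths and cycles that agree with its signs. The paths carry at most $\|p(T)-p^*\|_1$ in total. Every cycle through $e$ contains a discarded arc, since otherwise we could augment $x^*$ along it and obtain an equilibrium that uses $e$. By Lemma 2.2(2) and (B),
$$x_e(T)\le\Gamma^{-T+1}+m\Gamma^{-T-25}\le\Gamma^{-T+2}.$$
So $e\notin E^+$, and the claim holds.

It follows that each tree of $F^+$ has equal total budget and total price. Hence flow conservation determines $\bar x$ on $F^+$. It remains to show that $\bar x_f\ge0$ for each $f\in F^+$.

Compare the conservation equations of $\bar x$ and $x(T)$ across the fundamental cut of $f$. Every arc of $E^+$ in this cut has estimate at most $\tilde x_f$. Thus
$$|\bar x_f-x_f(T)|\le\Gamma^{-T+1}+m\Gamma^{-T+2}+\frac{2mT}{\Gamma}\,\tilde x_f<\frac{\tilde x_f}{2}\le x_f(T).$$
So $(\bar x,y^*)$ is feasible, and $\bar x$ is supported on arcs of zero slack. This proves part 2.

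### 6.3 Bounding the calls to the solver

Let $\Sigma_r$ be the set of integers within distance $r$ of $\Sigma$. For constant $r$, Theorem 1.2 gives $|\Sigma_r|=O(\sqrt n)$.

**Lemma 6.2.** *In a valid state at time $t$:*

1. *If the upper window $[h,h]$ fails the cost test, then $t+h\in\Sigma_{100}$.*
2. *If it fails the demand test, then $t-h\in\Sigma_{100}$.*
3. *If the base window fails a test, or if some live arc is expiring, then $t\in\Sigma_{100}$.*

*Proof.* In the first case, some middle arc has $|\gamma_e|\ge\Gamma^{-2}\beta/2$. This cost is a signed sum of at most $n$ equilibrium slacks of middle and high arcs. One of these slacks is at least $\Gamma^{-3}\beta=\Gamma^{-t-h-17}$. By (4), it is at most $\Gamma^{-t-h+24}$.

In the second case, some component has $|d_C|\ge\Gamma^{-2}\alpha/2$. Since $\alpha\ge\Gamma^{-t+37}$, (7) gives $|\operatorname{ex}_{x^*}(C)|\ge\Gamma^{-2}\alpha/4$. So some arc entering or leaving $C$ has $x^*_e\ge\Gamma^{h-t-17}$. This arc is live and not high, and therefore $x^*_e\le\Gamma^{h-t+24}$.

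For the third part, suppose that $t\notin\Sigma_{100}$. Live arcs have $s^*_e\le\Gamma^{-t+33}$, and hence $s^*_e\le\Gamma^{-t-100}$. By (5), none of them is expiring. By Lemma 2.1, $\|\hat y-y^*\|_\infty\le n\Gamma^{-t-100}$.

Arcs that are not high in the base window have $x^*_e\le\Gamma^{-t+74}$, and hence $x^*_e\le\Gamma^{-t-100}$. So all costs and demands examined in the base window are at most $\Gamma^{-t-99}$ in absolute value. The thresholds of the two tests are $\Gamma^{-t-66}$ and $\Gamma^{-t-25}$, so both tests pass. ∎

By Lemma 4.6, every upper window fails at least one test. Thus each label $h\ge51$ in use has $t+h\in\Sigma_{100}$ or $t-h\in\Sigma_{100}$, and there are $O(\sqrt n)$ classes.

By (4), a label changes by at most $5$ in a round, so only expiring arcs are discarded in step (e). After the first round, the reference forest is therefore set only when $t$ or $t-1$ lies in $\Sigma_{100}$. This proves part 3.

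Call a live arc *critical* in round $t$ if both $t-\ell_e$ and $t+\ell_e$ lie in $\Sigma_{300}$. Here $\ell_e$ is its label at the beginning of the round. Part 4 follows from the next two lemmas.

**Lemma 6.3.** *The middle arcs of a solved window, and the arcs of a rebuilt class, are critical in that round.*

*Proof.* For solved windows this follows from Lemma 6.2. In a rebuilt class, the old labels differ by at most $10$. If one of its arcs was a target of a solved window, then all of them were middle arcs of that window.

Otherwise, the class contains two old classes with different shifts, and its old labels differ by at most $2$. If both old classes were in upper windows, one failed the demand test and the other failed the cost test. Then Lemma 6.2 applies.

In the remaining case, all old labels lie in $[-29,52]$. One of the two shifts is nonzero, so that class was expiring or belonged to an upper window with $h\le52$. Lemma 6.2 gives $t\in\Sigma_{152}$, and the arcs are critical. ∎

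**Lemma 6.4.** *Each arc is critical in $O(\sqrt n)$ rounds.*

*Proof.* Let $\ell(t)$ be the label of the arc at time $t$. By (4) and Lemma 2.2(1), neither $t-\ell(t)$ nor $t+\ell(t)$ ever falls more than $9$ below an earlier value. Let $a_t$ and $a'_t$ be their running maxima.

In a critical round, both $a_t$ and $a'_t$ lie in $\Sigma_{309}$. Both sequences are nondecreasing, so the pair $(a_t,a'_t)$ takes at most $2|\Sigma_{309}|$ values over all critical rounds. Since $2t\le a_t+a'_t\le2t+18$, each value occurs in at most ten rounds. ∎

### 6.4 Running time

We now prove part 5. There are $O(n)$ rounds, each with $O(\sqrt n)$ classes and windows.

**Forests and tests.** A skeleton has the same components as its class. So $F$ can be computed from the union of the skeletons, in $\tilde O(n^{3/2})$ time per round. The tests of one window examine $O(n)$ numbers, and take $\tilde O(n)$ time by Lemma 7.2. The total is $\tilde O(n^{5/2})$.

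**Reference potentials.** These are computed $O(\sqrt n)$ times, in $\tilde O(n^2)$ time each.

**Solving and rebuilding.** In a given round, an arc is a middle arc of $O(1)$ windows. By part 4, the solved windows and the rebuilt classes contain $O(m\sqrt n)$ arcs in total. There are $O(n^{3/2})$ of them, and each adds $O(n)$ to the size. By Lemmas 2.4, 7.1 and 7.2, this work is within the claimed bound.

**Initialization and rounding.** Initialization is one application of Lemma 2.4 with $O(m)$ arcs. The estimates in a class are short multiples of a common power of $\Gamma$, so cancelling cycles takes $\tilde O(m+n^{3/2})$ time. It leaves $O(n^{3/2})$ nonzero payments of $\tilde O(n)$ bits each. Within a tree of $F^+$, all prices and payments have a common denominator of $\tilde O(n)$ bits. So the output is computed and written in $\tilde O(n^{5/2})$ time.

This completes the proof of Theorem 6.1. ∎

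## 7 Data Structures

### 7.1 Skeletons

We use the standard ball-growing construction of sparse spanners [Awe85].

**Lemma 7.1.** *A skeleton of $A\subseteq E$, together with the paths $P_e$, can be computed in $\tilde O(n+|A|)$ time.*

*Proof.* Pick a remaining node, and let $N_r$ be its ball of radius $r$ in the remaining graph. Take the least $r$ with $|N_{r+1}|\le2|N_r|$; then $r\le\log_2n$. Add a breadth-first tree of $N_{r+1}$ to the skeleton, delete $N_r$, and repeat.

Each step adds at most $2|N_r|$ arcs, and scans only arcs that it deletes. Both ends of a deleted arc lie in the tree just added, whose depth is at most $\lambda$. ∎

### 7.2 Reading digits

We cannot afford to compute $n$ digits of all $m$ logarithms $c_e$. Instead, we fix a skeleton $H$ of the initial set of live arcs, and compute $c_f$ to $2T+O(1)$ digits for $f\in H$ only. This takes $\tilde O(n^2)$ time [Bre76]. By (6), the cost $c_e$ of every live arc is a known signed sum of at most $2\lambda$ of these numbers.

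**Lemma 7.2.** *Fix a constant integer $a\ge100$. Given a window and $r$ of its middle or high arcs, we can compute the following in $\tilde O(n+r)$ time: the costs $\gamma_e$ of these arcs to within $\Gamma^{-a}\beta$, all $d_C$ to within $\Gamma^{-a}\alpha$, and all $q_C$ to within $\Gamma^{-a}$.*

*Proof.* Each required number $z$ is a signed sum of at most $\Gamma$ of the stored numbers $c_f$, $\hat y_v$, $\hat p_j$ and $b_i$. Let $\Gamma^{-k}$ be its unit, that is, $\beta$, $\alpha$ or $1$. By (9) and $q_C\le K$, we know that $|z|\le\Gamma^{-k+a}$.

Replace each stored term $\zeta$ by $\lfloor\Gamma^{k+a+2}\zeta\rfloor$. The resulting integer sum is within $2\Gamma$ of $\Gamma^{k+a+2}z$, so it determines $z$ to the required accuracy. Its absolute value is less than $\Gamma^{2a+3}/2$, so it suffices to compute it modulo $\Gamma^{2a+3}$. The residue of one term is read from $2a+3$ consecutive stored digits.

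In an upper window, we set $\pi=0$ at one node of each tree and propagate its residues along $F$. Each cost then needs $\tilde O(1)$ further time. The numbers $d_C$ and $q_C$ need one pass over the nodes. ∎

## A The Convex Flow Subroutine

Reductions from separable convex to linear optimization are classical [HS90], and [CKL+22] solves convex flow problems directly. We include a short proof of the form that we need.

*Proof of Lemma 2.4.* Let $f=\sum_af_a$, and work on the grid of multiples of $\eta=\Gamma^{-4k-2}$. By integrality of flow polytopes, some feasible grid circulation is within $\eta$ of the minimizer in each coordinate. So a best grid circulation $\xi^\circ$ has cost within $M\Gamma^k\eta$ of the optimum. We find an initial feasible grid circulation by one flow computation.

Given a feasible grid circulation $\xi$, put $\bar f_a(\delta)=f_a(\xi_a+\delta)-f_a(\xi_a)$. Let $g_a$ interpolate $\bar f_a$ linearly at those points $\delta\in\{0,\pm\eta,\pm2\eta,\pm4\eta,\dots\}$ with $\xi_a+\delta\in I_a$. The function $g_a$ is convex, has $O(\log\Gamma)$ pieces, and is at least $\bar f_a$ on its domain.

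Let $\delta=\xi^\circ_a-\xi_a\ne0$. There is a breakpoint $\delta'$ between $\delta/2$ and $\delta$. Convexity gives
$$g_a(\delta/2)\le\frac{\delta}{2\delta'}\,g_a(\delta')=\frac{\delta}{2\delta'}\,\bar f_a(\delta')\le\frac12\,\bar f_a(\delta).$$
So the circulation $(\xi^\circ-\xi)/2$ has $g$-cost at most $(f(\xi^\circ)-f(\xi))/2$. Adding a circulation of minimum $g$-cost to $\xi$ therefore at least halves the gap $f(\xi)-f(\xi^\circ)$.

Minimizing the $g$-cost is a minimum-cost flow problem with one arc per linear piece, and it has an optimum on the grid. We replace each slope by a multiple of $\eta$ within distance $\eta$. This adds $O(M\Gamma^k\eta)$ to the gap in each iteration. After scaling, the data are integers of size $\Gamma^{O(1)}$.

The initial gap is $\Gamma^{O(1)}$. After $O(\log\Gamma)$ iterations, the cost is within $\Gamma^{-3k}/2$ of the optimum. By strong convexity, the circulation is then within $\Gamma^{-k}$ of the minimizer. ∎
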